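\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\vir}{^{\mathrm{vir}}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Vanishing cycle insertions]{Gromov--Witten invariants with vanishing cycle insertions via degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
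The degeneration formula computes only those Gromov--Witten invariants whose insertions extend over the singular fibre. We remove this restriction for every projective double point degeneration, in all genera. An invariant with vanishing cycle insertions is the integral, over the usual spaces of relative stable maps, of the permanent of an explicit matrix of boundary classes. For a threefold acquiring a node, the formula turns a pair of odd insertions into the condition that the curve passes through the node. As an application, all primary invariants of the cubic threefold in positive degree are expressed by those of one toric threefold.
\end{abstract}

\maketitle

\section{Introduction}

The degeneration formula for Gromov--Witten (GW) invariants was proved in \cite{LR,IP} in symplectic geometry and by J.~Li \cite{Li1,Li2} in algebraic geometry. It applies when a smooth variety $X$ degenerates to a transverse union $Y_1\cup_DY_2$, and it has two ingredients. The virtual cycle of $X$ specializes to a sum of fibre products of relative virtual cycles. The insertions are then extended over the singular fibre and restricted to $Y_1$ and $Y_2$. The second ingredient fails for classes which meet the vanishing cycles. This is a long-standing limitation of the formula; for example, it confines the algorithm of \cite{MP} to non-vanishing cohomology.

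We prove here a degeneration formula for arbitrary insertions. We then use it to extend the conifold transition formula to odd classes, and to compute GW invariants of the cubic threefold in all genera.

Integration over the vanishing circles gives a map $\Res\colon H^*(X)\to H^{*-1}(D)$. Let $N$ be the logarithm of the monodromy, with the sign fixed in \eqref{defN}. Every invariant of $X$ reduces to \emph{balanced} ones, which have $m$ insertions of the form $N\alpha_j$, $m$ arbitrary insertions $\alpha'_j$, and further insertions $\gamma_i$ which extend. Our main result, Theorem \ref{main}, is the identity
\begin{equation}\label{mainformula}
\begin{aligned}
&\Big\langle\prod_i\tau_{a_i}(\gamma_i)\prod_{j=1}^m\tau_{b_j}(N\alpha_j)\,\tau_{b'_j}(\alpha'_j)\Big\rangle^X_{g,\beta}\\
&\qquad=\frac1{(m+1)!}\sum_\eta w(\eta)\int_{[M_\eta]\vir}\Psi\cdot\prod_i\ev_i^*\gamma_i\cdot\perm\,(P_{jk})_{j,k=1}^m .
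\end{aligned}
\end{equation}
The splittings $\eta$, the weights $w(\eta)$ and the spaces $M_\eta$ are those of Li's formula, which is the case $m=0$. The class $\Psi$ is the monomial in cotangent classes prescribed by the left side. The entry $P_{jk}$ is zero if the markings of $N\alpha_j$ and $\alpha'_k$ lie on different sides. Otherwise it is the class $\Res\alpha_j\otimes\Res\alpha'_k$, placed on the boundary divisor where both markings have fallen into $D$.

Earlier work reaches vanishing insertions by other routes. Okounkov and Pandharipande \cite{OP} treated target curves by relations special to curves. Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{ABPZ} treated complete intersections in projective space. They use the full monodromy group to trade primitive insertions for diagonals, and then degenerate invariants with prescribed nodes. Maulik and Ranganathan \cite{MR} showed, for any simple normal crossings degeneration, that the GW classes of the general fibre lie in the tautological span of those of the strata; their argument is only in part constructive. The principle that a monodromy invariant \emph{tensor} of insertions can be specialized, even when its factors cannot, comes from \cite{ABPZ,MR}. What is new here is an explicit specialization of a generating set of such tensors (Proposition \ref{special}). It requires no hypothesis on the monodromy. In the symplectic category, constraints passing through the neck are discussed in \cite[\S13]{IP}, and Parker \cite{Par} has a gluing formula for forms on exploded manifolds. Both use an enlarged relative theory, while \eqref{mainformula} uses the standard algebraic spaces.

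Suppose that a threefold $X$ acquires one node, with vanishing cycle $\delta$. Let $Y$ be the blow-up of the node and $E$ the exceptional divisor. Theorem \ref{node} states that, as series in the genus variable $u$,
\[
\langle\delta,\alpha,\Gamma\rangle^X=-(\delta,\alpha)\,\frac{\sin(u/2)}{u/2}\sum_{E\cdot\beta=1}\langle\Gamma\rangle^Y_\beta ,
\]
where $\Gamma$ is any product of descendants of positive degree classes of the nodal threefold. This complements the formula of Li and Ruan \cite{LR}, which involves only the classes with $E\cdot\beta=0$. Applying it along a degeneration to the Segre cubic gives our formula for the cubic threefold, Theorem \ref{cubic}. For this variety, odd insertions were studied in genus zero by Hu \cite{Hu}, and are covered in all genera by the recursive algorithm of \cite{ABPZ}.

Section 2 recalls Li's cycle formula and reduces the problem to balanced insertions. Section 3 specializes the invariant tensors, and Section 4 proves \eqref{mainformula}. Nodal threefolds are treated in Section 5 and the cubic threefold in Section 6. Two identities are deferred to the Appendix.

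\medskip

Notations: Cohomology has complex coefficients, and $(a,b)=\int a\cup b$. Source curves of absolute invariants are connected. To suppress Koszul signs, we tensor cohomology with an auxiliary Grassmann algebra, extend all operations by the Koszul rule, and in \eqref{mainformula}, \S\S2--4 and the Appendix take all insertions to be even. We write $\mathsf S=\sin(u/2)/(u/2)$.

\section{Degeneration theory and set-up}

\subsection{Review of the degeneration of the virtual cycle}

Let $\cX\to B$ be a flat projective morphism from a smooth variety to a smooth curve, smooth away from $0\in B$. We assume that $\cX_0=Y_1\cup Y_2$ is reduced, with $Y_1,Y_2$ smooth and meeting transversely along $D$. The $Y_a$ and $D$ may be disconnected. Let $\Delta$ be a small disc around $0$ and let $X$ be a smooth fibre over $\Delta$. We identify $H^*(\cX_0)$ with $H^*(\cX_\Delta)$.

For $\beta\in H_2(\cX_0,\ZZ)$, the bracket $\langle\cdots\rangle^X_{g,\beta}$ is the sum of the invariants of $X$ over all classes which specialize to $\beta$.

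A splitting $\eta$ distributes the genus, the degree and the markings between a possibly disconnected map to $(Y_1,D)$ and one to $(Y_2,D)$. The two maps have the same ordered list $\mu=(\mu_1,\dots,\mu_\ell)$ of contact orders, and they glue to a connected curve. Let $M_1,M_2$ be the two stacks of relative stable maps, and put
\[
M_\eta=M_1\times_{D^\ell}M_2,\qquad w(\eta)=\mu_1\cdots\mu_\ell/\ell!\,.
\]
The class $[M_\eta]\vir$ is the Gysin pull-back of $[M_1]\vir\times[M_2]\vir$ along the diagonal of $D^\ell$.

\begin{theo}[\cite{Li1,Li2}, see also \cite{AF}]\label{Li}
The stack $\cM$ of stable maps to expansions of the fibres of $\cX$, of given genus and degree, is proper over $B$. It has a virtual cycle which restricts to the usual one over $B\setminus0$, and over $0$ to the sum of the images of $w(\eta)[M_\eta]\vir$ under the gluing maps.
\end{theo}

In particular the two restrictions have the same integral against any cohomology class of $\cM_\Delta$.

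We need the local form of the expansions \cite{Li1}. Let $x,y$ be local equations of $Y_1,Y_2$, with $xy=t$ a coordinate on $B$. The standard model $\cX[k]\to B[k]$ has base coordinates $t_0,\dots,t_k$ with $t=t_0\cdots t_k$. Its central fibre is a chain of levels $0,\dots,k+1$, starting with $Y_1$ and ending with $Y_2$, and $t_j$ smooths the double locus between levels $j$ and $j+1$. The smooth locus of $\cX[k]\to B[k]$ is covered by open sets, one for each level $l$, on which
\begin{equation}\label{chart}
y=(\text{unit})\cdot t_0\cdots t_{l-1},\qquad x=(\text{unit})\cdot t_l\cdots t_k .
\end{equation}
Markings always map to this smooth locus. The expansions of the pair $(Y_1,D)$ are obtained by setting $t_k=0$ and keeping levels $0,\dots,k$, and similarly for $(Y_2,D)$.

\subsection{Residues and monodromy}

The manifold $X$ is obtained by removing tubular neighbourhoods of $D$ from $Y_1$ and $Y_2$ and gluing along a circle bundle $S\to D$. Put $H=H^*(X)$. Restriction to $S$ followed by integration over the circles defines an odd operator
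\[
\Res\colon H\to H^*(D).
\]
Let $K$ be its image. Up to sign, $\Res\alpha$ is the residue of $\alpha|_{Y_a\setminus D}$. Hence, for the inclusions $i_a\colon D\to Y_a$,
\begin{equation}\label{Kvan}
i_{a*}\rho=0\quad\text{and}\quad c_1(N_{D/Y_a})\,\rho=0\qquad(\rho\in K,\ a=1,2).
\end{equation}
Define a skew-adjoint operator $N$ on $H$ by
\begin{equation}\label{defN}
(N\alpha,\alpha')_X=(\Res\alpha,\Res\alpha')_D .
\end{equation}
We use the following standard facts \cite{Cl1}, \cite[Ch.~11]{PS}.
\begin{enumerate}
\item[(a)] The monodromy is $1\pm N$, and $N^2=0$.
\item[(b)] The image of $H^*(\cX_0)\to H$ is $\ker N=\ker\Res$. So the pairing on $K$ is nondegenerate.
\item[(c)] Put $F_{-1}=\im N$, $F_0=\ker N$ and $F_1=H$. On $H^k(X)$, the subspace $F_j$ is the part of weight at most $k+j$ in the limit mixed Hodge structure.
\end{enumerate}
We let $N$ act on $H^{\otimes r}$ as a derivation, and give $H^{\otimes r}$ the tensor product filtration. By the representation theory of $\mathfrak{sl}_2$,
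\begin{equation}\label{sl2}
\ker N\subset F_0,\qquad F_{-1}\subset\im N,\qquad F_0^{\perp}=F_{-1}\qquad\text{in }H^{\otimes r}.
\end{equation}

\subsection{Reduction to balanced insertions}

Fix $g$, $\beta$ and the descendant exponents, and view the bracket as a linear form $\Phi$ on $H^{\otimes r}$. It is monodromy invariant by deformation invariance. Hence
\begin{equation}\label{inv}
\Phi\circ N=0,\qquad \Phi(F_{-1})=0 .
\end{equation}
Let $I^{p,q}$ be the Deligne splitting of the limit mixed Hodge structure \cite[\S3.1]{PS}. Put
\[
H_j=\bigoplus_k\ \bigoplus_{p+q=k+j}I^{p,q}H^k(X).
\]
Then $H=H_{-1}\oplus H_0\oplus H_1$, with $H_{-1}=\im N$ and $H_0\subset\ker N$.

\begin{lemm}\label{balanced}
$\Phi$ vanishes on $H_{j_1}\otimes\dots\otimes H_{j_r}$ unless $j_1+\dots+j_r=0$.
\end{lemm}

\begin{proof}
The form $\Phi$ is the pairing with a rational class in $H^{2p}(X^r)$, for some $p$. This class is monodromy invariant, and it is algebraic on every smooth fibre. So it is a Hodge class of the limit mixed Hodge structure, and it lies in $I^{p,p}$. The Deligne splitting is compatible with tensor products and with the Poincar\'e pairing, which gives the claim.
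\end{proof}

By multilinearity, every invariant is therefore a sum of invariants having $m$ insertions from $H_{-1}$, $m$ insertions from $H_1$, and the others from $H_0$. These are of the form of the left side of \eqref{mainformula}.

\section{The space of pairs}

For $\alpha,\alpha'\in H$ the tensor
\[
\varepsilon(\alpha,\alpha')=N\alpha\otimes\alpha'-\alpha\otimes N\alpha'\in H^*(X\times X)
\]
is killed by $N$. In this section we find its specialization, up to an error in $F_{-1}$.

\subsection{Definition of $\cW$}

The fibre product $\cX\times_B\cX$ is singular along $D\times D$, with local equation $x_1y_1=x_2y_2$. Let $\cW$ be its blow-up along $Y_1\times Y_1$, whose ideal is $(x_1,x_2)$. The blow-up records the ratio $[x_1:x_2]=[y_2:y_1]$. In the chart
\begin{equation}\label{Wchart}
x_1=sx_2,\qquad y_2=sy_1,\qquad t=s\,x_2y_1,
\end{equation}
and in the symmetric one, we see that $\cW$ is smooth and that $\cW_0$ is a reduced simple normal crossings divisor. It is the union of
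\[
W_{aa}=\mathrm{Bl}_{D\times D}(Y_a\times Y_a)\quad(a=1,2),\qquad W_{12}=Y_1\times Y_2,\qquad W_{21}=Y_2\times Y_1 .
\]
In \eqref{Wchart}, $W_{11}$, $W_{22}$ and $W_{12}$ are cut out by $x_2$, $y_1$ and $s$ respectively.

The intersection $\Sigma=W_{11}\cap W_{22}$ is the exceptional divisor of both blow-ups, and is a $\PP^1$-bundle over $D\times D$. The pieces $W_{12}$ and $W_{21}$ are disjoint. They meet $W_{aa}$ in the strict transforms of $Y_a\times D$ and $D\times Y_a$. Each of these meets $\Sigma$ transversely in a copy of $D\times D$.

\subsection{The class $\sigma$}

Put $\rho=\Res\alpha$ and $\rho'=\Res\alpha'$, and pull $\rho\otimes\rho'$ back to $\Sigma$. With $\iota_a\colon\Sigma\to W_{aa}$ the inclusion, set
\[
\sigma_a(\rho,\rho')=\iota_{a*}(\rho\otimes\rho')\in H^*(W_{aa}).
\]

\begin{lemm}\label{exist}
There is a class $\sigma=\sigma(\rho,\rho')\in H^*(\cW_0)=H^*(\cW_\Delta)$ which restricts to $\sigma_a(\rho,\rho')$ on $W_{aa}$, and to zero on $W_{12}$ and $W_{21}$.
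\end{lemm}

\begin{proof}
The Mayer--Vietoris spectral sequence of a projective simple normal crossings variety degenerates at $E_2$, by weights. So it suffices to check that the four classes agree on double intersections.

The restriction of $\sigma_a$ to $Y_a\times D$ is $i_{a*}\rho\otimes\rho'$, which is zero by \eqref{Kvan}. The same holds for $D\times Y_a$.

The restriction of $\sigma_a$ to $\Sigma$ is $c_1(N_{\Sigma/W_{aa}})\,\rho\otimes\rho'$. Both normal bundles have degree $-1$ on the fibres of $\Sigma$, so the difference of their Chern classes is pulled back from $D\times D$. Restricting to the section $\Sigma\cap W_{12}$, we find that this difference is
\[
\pr_1^*c_1(N_{D/Y_1})-\pr_2^*c_1(N_{D/Y_2}).
\]
It kills $\rho\otimes\rho'$ by \eqref{Kvan}.
\end{proof}

\subsection{Calculation of $\sigma$ on the general fibre}

\begin{prop}\label{special}
We have $\sigma|_{X\times X}\equiv\varepsilon(\alpha,\alpha')$ modulo $F_{-1}(H\otimes H)$.
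\end{prop}

\begin{proof}
Both classes are killed by $N$. By \eqref{sl2} it is enough to compare their pairings with $F_0(H\otimes H)$. This space is spanned by the tensors
\[
\gamma\otimes\gamma'\quad(\gamma,\gamma'\in\ker N),\qquad N\lambda\otimes\lambda',\qquad \lambda\otimes N\lambda' .
\]
The sum of the last two lies in $\im N$, which pairs to zero with $\ker N$. So the first two kinds suffice. Below, each sign $\pm$ depends only on orientation conventions, and not on the even classes $\alpha,\alpha',\lambda,\lambda'$.

\smallskip
\noindent\textbf{[i].} Since $(N\alpha,\gamma)=(N\alpha',\gamma')=0$, the class $\varepsilon$ pairs to zero with $\gamma\otimes\gamma'$. Extend $\gamma,\gamma'$ over $\cX_\Delta$. Then
\[
\int_{X\times X}\sigma\cdot(\gamma\otimes\gamma')=\sum_{a,b}\int_{W_{ab}}\sigma\cdot(\gamma\otimes\gamma')=2\int_\Sigma\rho\gamma\otimes\rho'\gamma'=0,
\]
because the last integrand is pulled back from $D\times D$.

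\smallskip
\noindent\textbf{[ii].} Put $\kappa=\Re s\lambda$ and $\kappa'=\Res\lambda'$. By \eqref{defN},
\begin{equation}\label{epspair}
(\varepsilon,N\lambda\otimes\lambda')=(\rho,\kappa)(\rho',\kappa').
\end{equation}
Also by \eqref{defN}, $N\lambda$ is up to sign the push-forward of $\kappa$ from $S$. Hence
\[
(\sigma,N\lambda\otimes\lambda')=\pm\int_{S\times X}\sigma\cdot(\kappa\otimes\lambda').
\]
Take $S$ to be the boundary of a closed tubular neighbourhood $R$ of $D$ in $Y_1$. Along $S$ the family $\cX$ is a differentiable product, and $\cW$ agrees with $\cX\times_B\cX$ when the first point is near $S$. So $\sigma|_{S\times X}$ is the pull-back of $\sigma|_{S\times\cX_0}$ by the collapsing map $X\to\cX_0$.

Since $\sigma$ vanishes on $W_{12}$, its restriction to $W_{11}\cup W_{12}$ comes from a compactly supported class
\[
\tilde\sigma\in H^*(W_{11}\cup W_{12},W_{12})=H^*_c(W_{11}\setminus W_{12}).
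\]
The collapsing map identifies $U=Y_1\setminus D$ with an open subset of $X$. Thus the integral above is $\int_{S\times U}\tilde\sigma\cdot(\kappa\otimes\lambda'|_U)$.

Let $A$ be the part of $W_{11}\setminus W_{12}$ lying over $R\times Y_1$. It is a manifold with boundary $S\times U$, on which $\tilde\sigma$ has compact support. It contains $\Sigma^\circ=\Sigma\setminus W_{12}$ as a closed submanifold with complement $R\times U$. Extend $\kappa$ over $R$. The second projection $A\to Y_1$ is transverse to $D$, with preimage $\Sigma^\circ$. So the class $\kappa\otimes\lambda'|_U$ on $R\times U$ has residue $\pm\kappa\otimes\kappa'$ along $\Sigma^\circ$. Stokes' theorem, applied to the complement of a tube around $\Sigma^\circ$, gives
\begin{equation}\label{sigmapair}
(\sigma,N\lambda\otimes\lambda')=\pm\int_{\Sigma^\circ}\tilde\sigma\cdot(\kappa\otimes\kappa')
=\pm\int_\Sigma c_1(N_{\Sigma/W_{11}})\,\rho\kappa\otimes\rho'\kappa'
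=\pm(\rho,\kappa)(\rho',\kappa').
\end{equation}

\smallskip
\noindent\textbf{[iii].} By [i], \eqref{epspair} and \eqref{sigmapair}, we have $\sigma\equiv c\,\varepsilon$ for a sign $c$ independent of $\alpha,\alpha'$. To find it, integrate over the diagonal of $X$; this kills $F_{-1}$. The closure of the diagonal in $\cW$ is a copy of $\cX$. Its special fibre consists of $Y_1\subset W_{11}$ and $Y_2\subset W_{22}$, each meeting $\Sigma$ transversely in $D$. Therefore
\[
\int_X\sigma=2(\rho,\rho')=(N\alpha,\alpha')-(\alpha,N\alpha')=\int_X\varepsilon .
\]
If $K\neq0$, we can choose $(\rho,\rho')\ne0$ by (b), and so $c=1$. If $K=0$, then $\varepsilon=0$ and the sign is irrelevant.
\end{proof}

\section{The degeneration formula}

\subsection{Evaluation at a pair of markings}

Take two points in the smooth locus of the same fibre of $\cX[k]$, on levels $l$ and $l'$. By \eqref{chart}, the ideal $(x_1,x_2)$ pulls back to the ideal generated by $t_{\max(l,l')}\cdots t_k$, which is invertible. So the map from the fibre square of the smooth locus to $\cX\times_B\cX$ lifts uniquely to $\cW$. By uniqueness, these lifts are compatible with all identifications of standard models. We obtain, for any two markings $i,i'$, a morphism
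\[
\ev_{ii'}\colon\cM\to\cW
\]
lifting $(\ev_i,\ev_{i'})$. In the same way, two markings of a relative map to $(Y_a,D)$ define $\ev_{ii'}\colon M_a\to W_{aa}$.

On $M_1$, the pull-back of the divisor $\Sigma\subset W_{11}$ is locally cut out by
\begin{equation}\label{divisor}
t_0\cdots t_{\min(l,l')-1}.
\end{equation}
This is the product of the smoothing parameters of the double loci which separate $Y_1$ from both markings. The same description holds on $M_2$.

\subsection{Types A, B and C}

Given a splitting $\eta$, a pair of markings has one of three types.

Type A: Both markings lie on the side of $Y_1$.

Type B: Both markings lie on the side of $Y_2$.

Type C: The markings lie on different sides.

Suppose the splitting is at the double locus $t_j=0$. For type A we have $l,l'\le j$, so $x_1=x_2=0$ by \eqref{chart}. Then $\ev_{ii'}|_{M_\eta}$ is the composition $M_\eta\to M_1\to W_{11}$. Type B is symmetric. For type C we may assume $l\le j<l'$. Then the coordinate $s$ of \eqref{Wchart} is a unit times $t_l\cdots t_{l'-1}$, and so it vanishes. Thus $\ev_{ii'}|_{M_\eta}$ factors through $W_{12}$. By Lemma \ref{exist},
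\begin{equation}\label{types}
\ev_{ii'}^*\sigma(\rho,\rho')\big|_{M_\eta}=
\begin{cases}
\ev_{ii'}^*\sigma_1(\rho,\rho'),&\text{type A},\\
\ev_{ii'}^*\sigma_2(\rho,\rho'),&\text{type B},\\
0,&\text{type C}.
\end{cases}
\end{equation}

\subsection{Summation of the contributions}

Define $P_{jk}\in H^*(M_\eta)$ to be the right side of \eqref{types} for the markings carrying $N\alpha_j$ and $\alpha'_k$, with $\rho=\Res\alpha_j$ and $\rho'=\Res\alpha'_k$. Recall that $\perm(P_{jk})=\sum_{\pi\in S_m}\prod_jP_{j\pi(j)}$.

\begin{theo}\label{main}
Formula \eqref{mainformula} holds for all $g$ and $\beta$, all descendant exponents, all $\gamma_i\in H^*(\cX_0)$ and all $\alpha_j,\alpha'_j\in H^*(X)$. Together with Lemma \ref{balanced}, it computes $\langle\cdots\rangle^X_{g,\beta}$ for arbitrary insertions.
\end{theo}

\begin{proof}
Write $\gamma=\bigotimes_i\gamma_i$. Let $\varepsilon_{jk}$ and $\sigma_{jk}$ denote $\varepsilon(\alpha_j,\alpha'_k)$ and $\sigma(\Res\alpha_j,\Res\alpha'_k)$, placed at the markings of $N\alpha_j$ and $\alpha'_k$. Since $N\gamma=0$, Lemma \ref{wick} of the Appendix shows that the left side of \eqref{mainformula} equals
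\[
\frac1{(m+1)!}\sum_{\pi\in S_m}\Phi\Big(\gamma\otimes\bigotimes_j\varepsilon_{j\pi(j)}\Big).
\]
Every tensor factor here lies in $F_0$. By Proposition \ref{special}, replacing each $\varepsilon_{jk}$ by $\sigma_{jk}$ changes the argument of $\Phi$ by an element of $F_{-1}$. By \eqref{inv} the value is unchanged.

After this replacement the integrand is the restriction of a class on $\cM_\Delta$, namely the product of $\Psi$, the $\ev_i^*\gamma_i$, and the pull-backs of the $\sigma_{j\pi(j)}$. Theorem \ref{Li} and \eqref{types} now give the right side of \eqref{mainformula}. The last assertion follows from \S2.3 and fact (b).
\end{proof}

Since every class of $H^2(X)$ may now be inserted, the divisor equation also separates the curve classes of $X$ lying over $\beta$, up to torsion.

\subsection{Packaging the permanent by rubber integrals}

Each term of the permanent is a product of a class on $M_1$ and a class on $M_2$. We now expand these in terms of ordinary evaluation maps. Write $(Y,D)$ for either pair and $M$ for its stack of relative maps.

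The stack $\cT$ of expansions of $(Y,D)$ is smooth, with normal crossings boundary. Let $\cT_k\to\cT$ parametrize expansions with $k$ distinguished double loci, numbered starting from $Y$. Its normal bundle is a sum of $k$ line bundles, with first Chern classes $\nu_1,\dots,\nu_k$. Each $-\nu_j$ is the sum of the two cotangent classes of the target at the $j$-th double locus.

Put $M^{(k)}=M\times_\cT\cT_k$, with projection $\xi_k$ to $M$, and let $[M^{(k)}]\vir$ be the Gysin pull-back of $[M]\vir$. By the gluing theorem \cite{Li2,GV}, this is the usual weighted sum of fibre products of one space of maps to $(Y,D)$ and $k$ spaces of maps to rubber over $D$.

For a marking $i$, let $l(i)\in\{0,\dots,k\}$ be the number of distinguished double loci between $Y$ and $i$. It is locally constant on $M^{(k)}$, and $\ev_i$ maps to $D$ where $l(i)>0$. For a set $\mathcal P$ of disjoint pairs of markings, put
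\[
f_k=\prod_{(i,i')\in\mathcal P}\big(\nu_1+\dots+\nu_{\min(l(i),l(i'))}\big).
\]
Let $f_k^\flat$ be the polynomial obtained by keeping the monomials of $f_k$ divisible by $\nu_1\cdots\nu_k$, and dividing them by $\nu_1\cdots\nu_k$. It is zero unless all markings in $\mathcal P$ have $l(i)>0$.

\begin{prop}\label{rubber}
For classes $\rho_i\in K$,
\[
\prod_{(i,i')\in\mathcal P}\ev_{ii'}^*\sigma_a(\rho_i,\rho_{i'})\cap[M]\vir
=\sum_{k=0}^{|\mathcal P|}\xi_{k*}\Big(f_k^\flat\prod_{(i,i')\in\mathcal P}\ev_i^*\rho_i\,\ev_{i'}^*\rho_{i'}\cap[M^{(k)}]\vir\Big).
\]
\end{prop}

The proof is in the Appendix. For one pair only $k=1$ occurs: the two markings move into a rubber and carry the insertions $\rho_i,\rho_{i'}$ there.

\section{Nodal threefolds}

\subsection{Dimension count}

Let $X_0$ be a threefold with ordinary double points. Assume it is a fibre of a projective family over a curve, with smooth total space and smooth general fibre $X$. Let $\pi\colon Y\to X_0$ be the blow-up of the nodes. Its exceptional divisor $E$ is a disjoint union of quadric surfaces with normal bundle $\cO(-1,-1)$, and $c_1(Y)=\pi^*c_1(X_0)-E$.

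Fix $0\neq\beta\in H_2(X_0,\ZZ)$ and a product
\[
\Gamma=\prod_i\tau_{a_i}(\gamma_i),\qquad \gamma_i\in H^{>0}(X_0)\ \text{homogeneous}.
\]
For a smooth threefold with a continuous map to $X_0$, let $\langle\cdots\rangle_\beta$ be the sum of $u^{2g}\langle\cdots\rangle_{g,\beta'}$ over all $g$ and all $\beta'$ mapping to $\beta$. On $Y$, let $\langle\Gamma\rangle^Y_{\beta,e}$ be the part where $\beta'$ has intersection number $e$ with every component of $E$.

We use three degenerations with $(Y_1,D)=(Y,E)$.
\begin{enumerate}
\item[(I)] Make a base change of order two in the given family and blow up the singular points. Then $X$ degenerates to $Y\cup Y_2$, where $Y_2$ is a disjoint union of quadric threefolds.
\item[(II)] Degenerate $Y$ to the normal cone of $E$.
\item[(III)] If $Z\to X_0$ is a projective small resolution, degenerate $Z$ to the normal cone of the exceptional curves.
\end{enumerate}
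In each case the special fibre maps to $X_0$ and contracts $Y_2$ to the nodes. So the $\gamma_i$ vanish on $Y_2$ and on $E$, and all their markings lie on the side of $Y$.

Consider maps to $(Y,E)$ of a class over $\beta$, with contact orders $\mu=(\mu_1,\dots,\mu_\ell)$. For any genus and any number of components, the virtual cycle capped with $\Gamma$ has complex dimension
\begin{equation}\label{dim}
v-(2|\mu|-\ell),\qquad\text{where}\quad v=c_1(X_0)\cdot\beta-\sum_i\big(a_i+\tfrac12\deg\gamma_i-1\big).
\end{equation}

The next lemma is due to Li and Ruan \cite{LR} for primary insertions, and their argument applies unchanged.

\begin{lemm}\label{LiRuan}
$\langle\Gamma\rangle^X_\beta=\langle\Gamma\rangle^Y_{\beta,0}=\langle\Gamma\rangle^Z_\beta$, the last equality holding whenever $Z$ exists.
\end{lemm}

\begin{proof}
All three vanish unless $v=0$. If $v=0$, then \eqref{dim} forces $\mu=\emptyset$ in (I), (II) and (III). The source is connected and $\beta\ne0$, so the whole curve lies on the side of $Y$. Each series is therefore the sum of the invariants of $(Y,E)$ with empty contact, over all classes mapping to $\beta$.
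\end{proof}

\subsection{Contribution of one pair}

Assume now that $X_0$ has one node. Let $\delta\in H^3(X)$ be Poincar\'e dual to the vanishing sphere.

\begin{lemm}\label{universal}
There is a series $C(u)$, independent of $X_0$, $\beta$ and $\Gamma$, such that for all $\alpha\in H^3(X)$,
\[
\langle\delta,\alpha,\Gamma\rangle^X_\beta=(\delta,\alpha)\,C(u)\,\langle\Gamma\rangle^Y_{\beta,1}.
\]
\end{lemm}

\begin{proof}
Both sides vanish unless $\delta\neq0$ and $v=1$, which we assume. In (I), the Picard--Lefschetz formula gives $\im N=\CC\delta$. Write $\delta=N\alpha_0$. By \eqref{Kvan}, $K$ is the line in $H^2(E)$ spanned by the difference of the two rulings.

Apply Theorem \ref{main} with $m=1$, and expand the type A terms by Proposition \ref{rubber}. In every resulting term the curve has two parts. One is a map to $(Y,E)$ which carries exactly the insertions $\Gamma$. The other, which we call the cap, carries the two remaining markings. It maps to the quadric (type B), or to a rubber over $E$ followed by the quadric (type A).

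Both parts are nonempty and the curve is connected, so the contact $\mu$ between them is nonempty. By \eqref{dim}, $\mu=(1)$, and $\Gamma$ cuts the virtual cycle of the first part down to a $0$-cycle. Let $\mathsf R(u)$ be the genus series of the degrees of these $0$-cycles.

A cap then contributes only through the coefficient of $[E]$ in the push-forward of its class to $E$. This number is an integral determined by the quadric and its hyperplane section $E$. It is bilinear in $\Res\alpha_0$ and $\Res\alpha$, which lie on the line $K$. So it is a universal multiple of $(\Res\alpha_0,\Res\alpha)=(\delta,\alpha)$. Summing over caps, we get
\[
\langle\delta,\alpha,\Gamma\rangle^X_\beta=(\delta,\alpha)\,C_1(u)\,\mathsf R(u)
\]
with $C_1$ universal.

Next apply Li's formula to (II) and a class $\beta'$ with $E\cdot\beta'=1$. The part on the side of $Y$ has class $\beta'-\beta''$, with $\beta''$ effective in $E$. Hence $|\mu|=1-E\cdot\beta''\ge1$, with equality only for $\beta''=0$. By \eqref{dim}, $\mu=(1)$, and the other part has the class of one fibre of the $\PP^1$-bundle over $E$. Thus $\langle\Gamma\rangle^Y_{\beta,1}=C_2(u)\mathsf R(u)$, where $C_2$ is universal and $C_2(0)=1$. Take $C=C_1/C_2$.
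\end{proof}

\subsection{Calculation of $C(u)$}

We evaluate both sides on lines in a smooth cubic threefold $V$, with hyperplane class $h$.

Suppose that, on some threefold, the curves of class $\beta$ are all smooth, rational and unobstructed, and form a compact connected family $F$. The genus $g$ virtual cycle pushes forward to a multiple of $[F]$, since the dimensions agree. Primary insertions, even or odd, are pulled back from $F$. So Pandharipande's formula for degenerate contributions \cite{Pa} gives
\begin{equation}\label{ghost}
\sum_gu^{2g}\langle\gamma_1,\dots,\gamma_r\rangle_{g,\beta}=\mathsf S^{\,c_1\cdot\beta-2}\,\langle\gamma_1,\dots,\gamma_r\rangle_{0,\beta}.
\end{equation}

For lines on $V$ the exponent is $0$. We recall the genus zero invariant (cf.\ \cite{Be}). Six lines pass through a general point, so the coefficient of $qh^2$ in the quantum product $h\star[\mathrm{pt}]$ is $2$. For $\alpha,\alpha'\in H^3(V)$, degree reasons give $h\star\alpha=0$ and
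\[
\alpha\star\alpha'=(\alpha,\alpha')[\mathrm{pt}]+\tfrac13\langle\alpha,\alpha',h^2\rangle_{0,1}\,qh .
\]
The coefficient of $qh^2$ in $h\star(\alpha\star\alpha')=0$ yields $\langle\alpha,\alpha',h^2\rangle_{0,1}=-6(\alpha,\alpha')$.

Let $V$ degenerate to a general one-nodal cubic. Then $\delta\ne0$, and $Y$ is the blow-up of $\PP^3$ along a smooth $(2,3)$ curve \cite{CG}. The curves with $h\cdot\beta=E\cdot\beta=1$ are the fibres over this curve, that is, the lines through the node. They have normal bundle $\cO\oplus\cO(-1)$, and they sweep out a cone of degree $6$. By \eqref{ghost}, their series with insertion $h^2$ is $6\,\mathsf S^{-1}$.

Lemma \ref{universal} now reads $-6=6\,C(u)\,\mathsf S^{-1}$. So $C(u)=-\mathsf S$, which proves the following.

\begin{theo}\label{node}
Let $X$ degenerate as above to a threefold $X_0$ with one node and vanishing cycle $\delta$. For all $\alpha\in H^3(X)$, all $\beta\ne0$, and all products $\Gamma$ of descendants of classes in $H^{>0}(X_0)$,
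\[
\langle\delta,\alpha,\Gamma\rangle^X_\beta=-(\delta,\alpha)\,\frac{\sin(u/2)}{u/2}\,\langle\Gamma\rangle^Y_{\beta,1}.
\]
\end{theo}

\section{The cubic threefold}

\subsection{A toric model}

Let $p_1,\dots,p_4$ be the coordinate points of $\PP^3$, let $p_5=[1:1:1:1]$, and let $L_{ij}$ be the line through $p_i$ and $p_j$. Blow up $p_1,\dots,p_4$, and then the strict transforms of
\begin{equation}\label{five}
L_{12},\quad L_{13},\quad L_{14},\quad L_{23},\quad L_{24}.
\end{equation}
The result is a smooth projective toric threefold $T_0$. Let $Z$ be its blow-up at $p_5$, and let $T$ be its blow-up at any torus fixed point. Then $T$ is toric, and moving the centre gives a deformation from $Z$ to $T$.

On both, let $\mathsf H$ be the pull-back of the plane class. Let $E_1,\dots,E_5$ be the total transforms of the exceptional divisors of the five points, and $G_1,\dots,G_5$ those of the five lines. Put
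\[
h=2\mathsf H-E_1-\dots-E_5 .
\]

\subsection{A chain of degenerations}

The quadrics through $p_1,\dots,p_5$ map $\mathrm{Bl}_{p_1,\dots,p_5}\PP^3$ onto the Segre cubic $\{f_S=0\}\subset\PP^4$. This map is a small resolution, contracting the ten lines $L_{ij}$ to the ten nodes \cite[\S9.4]{Do}.

The quadrics are $\sum_{i<j\le4}c_{ij}x_ix_j$ with $\sum c_{ij}=0$. For $i,j\le4$, the node of $L_{ij}$ is the functional $c_{ij}$, and the node of $L_{i5}$ is $\sum_{j\neq i}c_{ij}$. So the nodes of the lines \eqref{five} are linearly independent. Choose coordinates $z_1,\dots,z_5$ on $\PP^4$ in which they are the coordinate points $e_1,\dots,e_5$. Each of the other five nodes then has at least three nonzero coordinates.

Let $\varphi$ be a general combination of the monomials $z_az_bz_c$ with $a<b<c$. It is singular at the $e_i$ and nonzero at the other five nodes. For successively small $s_6,s_5,\dots,s_1\neq0$, put
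\[
f_5=f_S+s_6\varphi,\qquad f_{j-1}=f_j+s_jz_j^3\quad(j=5,\dots,1).
\]
The singularities of $\{f_j=0\}$ are exactly $j$ nodes, at $e_1,\dots,e_j$. Let $V_j$ be their blow-up, with exceptional divisors $G_1,\dots,G_j$. Then $V_0=V$ is a smooth cubic. Blowing up the nodes which persist in each pencil, we obtain families as in \S5.1:
\begin{itemize}
\item $V_{j-1}$ acquires one node, whose blow-up is $V_j$.
\item $V_5$ acquires five nodes, with small resolution $Z$.
\end{itemize}
The class $h$ and the divisors $G_i$ already present extend over each family.

\begin{lemm}\label{nonzero}
The vanishing cycle $\delta_j\in H^3(V_{j-1})$ is nonzero for $j=1,\dots,5$.
\end{lemm}

\begin{proof}
We use the standard topology of nodal threefolds \cite{Cl2}. The difference $b_2(V_j)-b_2(V_{j-1})$ is $1$ if $\delta_j\ne0$ and $2$ if $\delta_j=0$. Moreover $H^2(V_5)$ is the annihilator in $H^2(Z)$ of the five exceptional curves $L_{34},L_{15},\dots,L_{45}$. Their intersection numbers with $\mathsf H,E_1,\dots,E_5$ show that these curves are linearly independent. Since $b_2(Z)=11$, we get $b_2(V_5)=6=b_2(V_0)+5$.
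\end{proof}

\subsection{The formula}

Let $B(d,m)$ be the set of classes $\beta\in H_2(T,\ZZ)$ with
\[
h\cdot\beta=d,\qquad G_i\cdot\beta=1\ \ (i\le m),\qquad G_i\cdot\beta=0\ \ (i>m).
\]

\begin{theo}\label{cubic}
Let $V$ be a smooth cubic threefold, let $d\geq1$, and let $\Gamma=\prod_i\tau_{a_i}(h^{k_i})$ with all $k_i\ge1$. For $0\le m\le5$ and $\alpha_1,\dots,\alpha_{2m}\in H^3(V)$,
\[
\sum_gu^{2g}\langle\alpha_1,\dots,\alpha_{2m},\Gamma\rangle^V_{g,d}
=\Pf\big((\alpha_i,\alpha_j)\big)\Big(-\frac{\sin(u/2)}{u/2}\Big)^m\sum_gu^{2g}\sum_{\beta\in B(d,m)}\langle\Gamma\rangle^T_{g,\beta}.
\]
Only finitely many $\beta$ contribute. The invariants with an odd number, or more than ten, of primary insertions from $H^3(V)$ vanish.
\end{theo}

\begin{proof}
The monodromy group of cubic threefolds is Zariski dense in $\mathrm{Sp}(H^3(V))=\mathrm{Sp}_{10}$ \cite[5.10]{De}. As a function of its primary insertions from $H^3(V)$, an invariant is an alternating form preserved by this group. So it is a multiple of a power of the symplectic form. This gives the vanishing statement, and shows that the left side is the Pfaffian times a series $\Theta_m$.

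To compute $\Theta_m$, we construct pairs $\delta_j,\delta'_j\in H^3(V_{j-1})$ with $(\delta_j,\delta'_j)=1$, which is possible by Lemma \ref{nonzero}. Since a quadric surface has $H^3=0$, every class in $H^3(V_j)$ is pulled back from the nodal fibre of the $j$-th family. It therefore gives a class in $H^3(V_{j-1})$. Classes obtained in this way are orthogonal to $\delta_j$ and keep their mutual pairings. Transporting the first $m$ pairs back to $V$, we get $2m$ classes with Pfaffian $1$.

Insert these classes and follow the chain. At step $j\le m$, all insertions other than $\delta_j,\delta'_j$ come from the nodal fibre. Theorem \ref{node} removes this pair, imposes $G_j\cdot\beta=1$, and contributes the factor $-\mathsf S$. At step $j>m$, Lemma \ref{LiRuan} imposes $G_j\cdot\beta=0$. A last application of Lemma \ref{LiRuan} passes from $V_5$ to $Z$, and deformation invariance passes from $Z$ to $T$.

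Finally, by the proof of Lemma \ref{LiRuan}, a contributing class is the image of an effective class on the blow-up of all ten nodes of the Segre cubic. Its intersection numbers with $h$ and with all ten exceptional divisors are prescribed. This fixes its degree for an ample class, so there are finitely many such classes.
\end{proof}

By virtual localization \cite{GP}, each invariant of $T$ is a finite sum of products of triple Hodge integrals. With the string equation, Theorem \ref{cubic} thus gives every primary invariant of $V$ of positive degree, with no recursion on the genus or the degree. It does not evaluate descendants of the unit or of odd classes.

\begin{rema}
The case $m=d=1$ was used to fix $C(u)$, but $m=2$, $d=1$ is an independent check. There is one line through two nodes, and the formula gives $\langle\alpha_1,\dots,\alpha_4\rangle^V_{0,1}=\Pf((\alpha_i,\alpha_j))$. This agrees with the theorem of Clemens and Griffiths \cite{CG} that the surface of lines has class $\theta^3/3!$ in the intermediate Jacobian.
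\end{rema}

\appendix
\section{Two identities}

\subsection{Invariant forms}

\begin{lemm}\label{wick}
Let $\Phi$ be a linear form on $H^{\otimes m}\otimes H^{\otimes m}$ with $\Phi\circ N=0$. Let $\varepsilon_{jk}$ be $\varepsilon(\alpha_j,\alpha'_k)$, placed in the $j$-th slot of the first factor and the $k$-th slot of the second. Then
\[
\sum_{\pi\in S_m}\Phi\Big(\bigotimes_j\varepsilon_{j\pi(j)}\Big)=(m+1)!\ \Phi\big(N\alpha_1\otimes\dots\otimes N\alpha_m\otimes\alpha'_1\otimes\dots\otimes\alpha'_m\big).
\]
\end{lemm}

\begin{proof}
Let $s_k\in H^{\otimes m}$ be the sum of the $\binom mk$ tensors having $\alpha_j$ in exactly $k$ slots and $N\alpha_j$ in the others. Let $s'_k$ be the sum of those having $N\alpha'_j$ in exactly $k$ slots and $\alpha'_j$ in the others. Put $A_k=\Phi(s_k\otimes s'_k)$. Since $N^2=0$,
\[
0=\Phi\big(N(s_{k+1}\otimes s'_k)\big)=(m-k)A_k+(k+1)A_{k+1}.
\]
Hence $A_k=(-1)^k\binom mkA_0$. Exactly $k!\,(m-k)!$ permutations carry one given $k$-subset to another. So the left side of the lemma is
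\[
\sum_{k=0}^m(-1)^kk!\,(m-k)!\,A_k=(m+1)!\,A_0.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{rubber}}

We use induction on $|\mathcal P|$. For $\mathcal P=\emptyset$ both sides are $[M]\vir$. Add a pair $(i,i')$ and put $l=\min(l(i),l(i'))$. Capping with $\ev_{ii'}^*\sigma_a(\rho_i,\rho_{i'})$ means intersecting with the pull-back of the Cartier divisor $\Sigma$, and then capping with $\ev_i^*\rho_i\,\ev_{i'}^*\rho_{i'}$ on its support.

By \eqref{divisor}, this divisor has one summand for each double locus which separates $Y$ from both markings. On $M^{(k)}$, the distinguished double loci among these contribute $\nu_1+\dots+\nu_l$. Each of the others contributes a part of $[M^{(k+1)}]\vir$, on which it has become distinguished. So the new coefficient of $[M^{(k)}]\vir$ is
\begin{equation}\label{step}
(\nu_1+\dots+\nu_l)\,f_k^\flat+\sum_{j=1}^l f_{k-1,j}^\flat .
\end{equation}
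Here $f_{k-1,j}$ is the polynomial $f_{k-1}$ for the levels obtained by forgetting the $j$-th double locus, written in the remaining variables.

By definition, $f_{k-1,j}=f_k|_{\nu_j=0}$. A monomial of $\nu_jf_k$ is divisible by $\nu_1\cdots\nu_k$ in exactly two cases: the corresponding monomial of $f_k$ contains all the variables, or it contains all of them except $\nu_j$. Therefore \eqref{step} equals $\big((\nu_1+\dots+\nu_l)f_k\big)^\flat$, which completes the induction. \qed

\end{document}
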